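\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=2cm,right=2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\vr}{\varrho}
\newcommand{\vm}{\mathbf{m}}
\newcommand{\vn}{\mathbf{n}}
\newcommand{\vp}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\iO}{\int_\Omega}
\newcommand{\II}{\mathbb{I}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
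\newcommand{\Cw}{C_{\rm weak}}
\newcommand{\ddt}{\frac{\rm d}{{\rm d}t}}
\newcommand{\dd}{\,{\rm d}}

\title{Admissible weak solutions to the compressible Euler system:\\
existence for all finite energy data and strong continuity in time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider the isentropic Euler system in a bounded $C^2$ domain of $\R^d$, $d\ge2$, with arbitrary initial data of finite energy. For $1<\gamma\le 1+2/d$ we prove that there is a global weak solution whose energy is non--increasing on $[0,\infty)$, with no initial jump. Admissible solutions are unique up to a time $T^*\in[0,\infty]$. After $T^*$, the sets of times at which they fail to be strongly continuous are exactly the $F_\sigma$ sets of measure zero. For every $\gamma>1$, the same characterization holds from $t=0$ on if an arbitrarily small initial jump of the energy is allowed. The proof combines a regularization of subsolutions that respects the initial and boundary conditions with an oscillatory lemma that prescribes a lower semicontinuous energy profile at every time.
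\end{abstract}

\section{Introduction}

The subject of this paper is the \emph{isentropic Euler system} for a density $\vr$ and a momentum $\vm$,
\begin{equation}\label{euler}
\partial_t\vr+\Div\vm=0,\qquad
\partial_t\vm+\Div\Big(\frac{\vm\otimes\vm}{\vr}\Big)+\nabla p(\vr)=0,\qquad p(\vr)=a\vr^\gamma,
\end{equation}
with $a>0$, $\gamma>1$. The gas fills a bounded domain $\Omega\subset\R^d$, $d\ge2$, of class $C^2$, and
\begin{equation}\label{data}
\vm\cdot\vn|_{\partial\Omega}=0,\qquad [\vr,\vm](0,\cdot)=U_0=[\vr_0,\vm_0].
\end{equation}
The total energy of a state $U=[\vr,\vm]$ is
\[
E(U)=\iO\Big[\frac12\frac{|\vm|^2}{\vr}+P(\vr)\Big]\dd x,\qquad P=\frac{p}{\gamma-1}.
\]
A weak solution on $[0,T]$ is \emph{admissible} if
\begin{align}
E(U(t))&\le E(U(s))&&\text{for a.a. } s\in(0,T)\text{ and all } t\in[s,T],\label{adm1}\\
E(U(t))&\le E_0:=E(U_0)&&\text{for all } t\in[0,T].\label{adm2}
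\end{align}

Building on De Lellis and Sz\'ekelyhidi \cite{DS1,DS2}, Chiodaroli \cite{Ch} and Feireisl \cite{Fe}, Abbatiello and Feireisl \cite{AF} constructed solutions that satisfy \eqref{adm1} and are strongly discontinuous at each point of a given countable set of times. They assume that $\vr_0$, $\vm_0$ and $\Div\vm_0$ are Riemann integrable and that $\vr_0$ is bounded away from zero. Their energy profile is Riemann integrable and is attained for a.a.\ $t$, after a sufficiently large constant has been added to it. Thus \eqref{adm2} is lost.

Condition \eqref{adm2} is the one needed for weak--strong uniqueness, and it is harder to achieve. On the torus, for $\gamma\le1+2/d$, Chen, Vasseur and Yu \cite{CVY} obtained global admissible solutions for a \emph{dense} set of data. Boutros and Markfelder \cite{BM} did so with the local energy inequality; see also \cite{CF} for a local in time result. For the \emph{incompressible} system on the torus, Demmel and Wiedemann \cite{DW} have very recently proved existence of admissible solutions for \emph{all} data of finite energy. They leave open the case of domains with boundary, the energy inequality between all pairs of times, and the local energy inequality. We are not aware of an existence theorem for \eqref{euler}--\eqref{adm2} with general data.

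We prove the following for \emph{all} data of finite energy, vacuum included.
\begin{itemize}
\item For every $\gamma>1$, each bounded lower semicontinuous function with infimum above $E_0$ is the energy of infinitely many weak solutions, at \emph{every} time in $(0,T)$.
\item For $\gamma\le1+2/d$ there is a global weak solution with $E(U(t))\le E(U(s))$ for \emph{all} $0\le s\le t$. Admissible solutions are unique up to a critical time $T^*$. After $T^*$ there are infinitely many, and they can be made to satisfy the local energy inequality there.
\item The possible sets of times of strong discontinuity are exactly the $F_\sigma$ sets of measure zero.
\end{itemize}
The range $\gamma\le1+2/d$ covers $\gamma\le5/3$ for $d=3$ and the shallow water system for $d=2$.

Several ideas are borrowed. The use of weak limits of approximate solutions as subsolutions comes from \cite{SW,CVY}. From \cite{DW} we take the idea of creating an energy gap by restarting and averaging subsolutions, and of spending the gap on a mollification whose scale depends on time. It is also remarked in \cite{DW} that non--uniqueness is equivalent to the existence of a subsolution with an energy deficit. The energy flux is treated as an unknown of the differential inclusion as in \cite{GK,Ma,BM}.

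The main new ingredient is a regularization lemma valid in the presence of walls and vacuum. We describe subsolutions by an inequality which expresses that the wall can push the gas but cannot pull it, and we recover a continuous Reynolds stress by duality. The second new ingredient is a convex function that controls fourth moments while the energy is raised to a discontinuous profile.

The results are stated in Section \ref{M}. Section \ref{O} contains the convex integration and Section \ref{R} the regularization. The theorems are proved in Section \ref{A}.

\section{Preliminaries, main results}\label{M}

A \emph{state} is a pair $U=[\vr,\vm]$ with $\vr\ge0$, $\iO\vr>0$, $\vm=0$ a.e.\ on $\{\vr=0\}$, and $E(U)<\infty$. Quotients by $\vr$ are set to zero on $\{\vr=0\}$. Sets of states with bounded energy are bounded in the reflexive space
\[
X=L^\gamma(\Omega)\times L^{\frac{2\gamma}{\gamma+1}}(\Omega;\R^d),
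\]
and $E$ is convex and weakly lower semicontinuous. We write $D\vp$ for the symmetric part of $\nabla\vp$, and
\[
\FF(U)=\frac{\vm\otimes\vm}{\vr}+p(\vr)\II,\qquad
\TT_0=\big\{\vp\in C^1(\Ob;\R^d)\ \big|\ \vp\cdot\vn|_{\partial\Omega}=0\big\}.
\]
Symmetric matrices are ordered as quadratic forms.

A \emph{weak solution} on $[0,T]$ is a curve of states $U\in\Cw([0,T];X)$ with bounded energy and $U(0)=U_0$ such that, in $\mathcal D'(0,T)$,
\begin{align}
\ddt\iO\vr\psi&=\iO\vm\cdot\nabla\psi&&\text{for all }\psi\in C^1(\Ob),\label{mass}\\
\ddt\iO\vm\cdot\vp&=\iO\FF(U):D\vp&&\text{for all }\vp\in\TT_0.\label{mom}
\end{align}
This is equivalent to the usual formulation with time dependent test functions. A weak solution on $[0,T)$, $T\le\infty$, is a weak solution on each $[0,T']$, $T'<T$.

\begin{Definition}\label{profile}
Let $0\le\tau<T$ and $e:(\tau,T]\to\R$. A weak solution on $[0,T]$ has the \emph{profile $e$ after $\tau$} if:
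\begin{itemize}
\item $E(U(t))=e(t)$ for every $t\in(\tau,T)$, and $E(U(T))\le e(T)$;
\item $\vr$ is continuous and positive in $(\tau,T)\times\Ob$, and $\|\vm(t)\|_{L^4(\Omega)}$ is locally bounded in $(\tau,T)$;
\item the local energy balance
\begin{equation}\label{local}
\partial_t\Big(\frac{|\vm|^2}{2\vr}+P(\vr)\Big)
+\Div\Big[\Big(\frac{|\vm|^2}{2\vr}+P(\vr)+p(\vr)\Big)\frac{\vm}{\vr}\Big]=\frac{e'}{|\Omega|}
\end{equation}
holds weakly, with test functions in $C^1_c((\tau,T)\times\Ob)$.
\end{itemize}
\end{Definition}

If $e$ agrees a.e.\ with a non--increasing function, then \eqref{local} gives the local energy inequality for $\tau<t<T$.

\subsection{Main results, solutions with prescribed energy}

\begin{Theorem}\label{T1}
Let $\gamma>1$, $0<T<\infty$, and let $U_0$ be any state. Let $e:(0,T]\to\R$ be bounded and lower semicontinuous, with $\inf e>E_0$.

Then there are infinitely many weak solutions on $[0,T]$ with the profile $e$ after $0$. If $\gamma\le1+2/d$, it suffices that $e(t)>E_0$ for each $t\in(0,T]$.
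\end{Theorem}

Lower semicontinuity is necessary, because weak solutions are weakly continuous. The threshold $E_0$ cannot be lowered in general, because a constant state at rest is the only minimizer of $E$ with its mass.

\subsection{Solutions without initial energy jump}

\begin{Theorem}\label{T2}
Let $1<\gamma\le1+2/d$ and let $U_0$ be any state.
\begin{itemize}
\item[(a)] There is a weak solution on $[0,\infty)$ such that
\[
E(U(t))\le E(U(s))\quad\text{for all }0\le s\le t<\infty.
\]
\end{itemize}
Moreover, there is a time $T^*\in[0,\infty]$ with the following properties.
\begin{itemize}
\item[(b)] All weak solutions satisfying \eqref{adm2} coincide for $t\le T^*$. For $t<T^*$ their energy equals $E_0$.
\item[(c)] If $T^*<\infty$, there is a continuous non--increasing function $H_*:(T^*,\infty)\to(0,E_0)$ such that the following holds. For any $T\in(T^*,\infty)$ and any bounded lower semicontinuous $e>H_*$ on $(T^*,T]$, the solution from {\rm(b)} has infinitely many extensions from $[0,T^*]$ to $[0,T]$ with the profile $e$ after $T^*$.
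\end{itemize}
\end{Theorem}

The choice $e\equiv E_0$ in (c) shows that $T^*$ is exactly the time at which uniqueness of admissible solutions ends.

\subsection{Strong continuity in time}

As in \cite{AF}, a solution is called \emph{strongly continuous} at a time $t$ if it is continuous at $t$ as a map into $L^1(\Omega;\R^{1+d})$.

\begin{Theorem}\label{T3}
Let $U_0$ be any state and $0<T<\infty$. Assume one of the following:
\begin{itemize}
\item[(I)] $\gamma>1$, $\tau=0$, and $\ep>0$ is arbitrary;
\item[(II)] $1<\gamma\le1+2/d$, $\tau=T^*<T$, and $\ep=0$.
\end{itemize}
Then, for a set $\mathcal S\subset(\tau,T)$, the following are equivalent:
\begin{itemize}
\item[(i)] $\mathcal S$ is an $F_\sigma$ set of Lebesgue measure zero.
\item[(ii)] There is a weak solution satisfying \eqref{adm1} and $\sup_{[0,T]}E(U)\le E_0+\ep$ whose set of times of strong discontinuity in $(\tau,T)$ equals $\mathcal S$.
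\end{itemize}
If {\rm(i)} holds, there are infinitely many such solutions that satisfy \eqref{local} with zero right--hand side. If $\mathcal S$ is countable, there are also infinitely many whose energy is non--increasing on the whole of $(\tau,T)$.
\end{Theorem}

\begin{Remark}
Before $T^*$, admissible solutions are strongly continuous by Theorem \ref{T2}(b) and Lemma \ref{strong} below. The data with $T^*=0$ are dense among all states in the $L^1$ topology. To see this, apply Theorem \ref{T1} with a continuous strictly decreasing profile below $E_0+\ep$. Each state $U(s)$, $0<s<T$, then has $T^*=0$ by (b). By Lemma \ref{strong}, it is close to $U_0$ if first $\ep$ and then $s$ are chosen small.
\end{Remark}

\begin{Remark}
We do not remove the initial jump when $\gamma>1+2/d$, and we make no claim about the local energy inequality at times $t\le T^*$. In contrast with \cite{AF}, the pressure is a power law and the solutions are not asserted to be bounded.
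\end{Remark}

\section{Oscillatory lemma}\label{O}

In this section the density is a parameter. The unknown is $z=(\vm,\Sigma,Q)\in\R^d\times\R^{d\times d}_{\rm sym}\times\R^d$, which stands for the momentum, the convective stress and the energy flux. The value corresponding to a velocity $v$ is
\[
z_\vr(v)=\vr\,\Big(v,\ v\otimes v,\ \big(\tfrac12|v|^2+P'(\vr)\big)v\Big).
\]
Perturbations $(w,V,Z)$ of $z$ will solve
\begin{equation}\label{lin}
\Div w=0,\qquad\partial_tw+\Div V=0,\qquad\tfrac12\partial_t\tr V+\Div Z=0.
\end{equation}

\subsection{Control of fourth moments}

Put $R=R(\vr,z)=\Sigma-\vm\otimes\vm/\vr$ and $\OO=\{(\vr,z)\mid\vr>0,\ R>0\}$. On the open set $\OO$ define
\[
W(\vr,z)=\inf\Big\{\sum_i\lambda_i|v_i|^4\ \Big|\ z=\sum_i\lambda_iz_\vr(v_i)\text{ is a finite convex combination}\Big\}.
\]

\begin{Lemma}\label{LW}
The function $W$ is finite and continuous in $\OO$. With $u=\vm/\vr$ and $C=C(d)$,
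\begin{gather}
|u|^4\le W,\qquad\big|Q-\big(\tfrac12|u|^2+P'(\vr)\big)\vm\big|\le C(\vr\,W\tr R)^{1/2},\label{W1}\\
1+W(\vr,\vm,\Sigma+\vr c\II,Q)\le\big(1+C(c+c^2)\big)\big(1+W(\vr,z)\big)\quad\text{for }c\ge0.\label{W2}
\end{gather}
Moreover, given $(\vr,z)\in\OO$ and $\alpha\in(0,1)$, there are $\ell\in\R$ and a multiple $\bar z=(\bar\vm,\bar\Sigma,\bar Q)$ of a difference $z_\vr(v)-z_\vr(v')$ such that, for all $|s|\le1$,
\begin{equation}\label{seg}
(\vr,z+s\bar z)\in\OO,\quad W(\vr,z+s\bar z)<W(\vr,z)+\ell s+\alpha,\quad
\frac{(\tr R(\vr,z))^3}{1+W(\vr,z)}<C\vr|\bar\vm|^2.
\end{equation}
\end{Lemma}

\begin{proof}
Let $A>0$ be a matrix with least eigenvalue $\mu$, and let $b=\beta\hat b$ with $|\hat b|=1$. There is a random vector $g$ with finitely many values such that
\begin{equation}\label{rand}
\langle g\rangle=0,\quad\langle g\otimes g\rangle=A,\quad\langle|g|^2g\rangle=b,\quad
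\langle|g|^4\rangle\le C\big(|A|^2+|b|^2/\mu\big),
\end{equation}
where $\langle\cdot\rangle$ is the mean. Indeed, let $\xi$ have mean zero and take as values the two roots of $\xi^2=(\beta/\mu)\xi+\mu$. Its next three moments are $\mu$, $\beta$ and $\mu^2+\beta^2/\mu$. Let $g'=\sum\pm\sqrt{\mu_i}\,e_i$, where $(\mu_i,e_i)$ are the eigenpairs of $A-\mu\hat b\otimes\hat b\ge0$ and the signs are fair and independent of each other and of $\xi$. Then $g=\xi\hat b+g'$ satisfies \eqref{rand}.

For any vector $v$ we have
\[
\langle|v+g|^2(v+g)\rangle=|v|^2v+2Av+(\tr A)v+b.
\]
Taking $v=u$, $A=R/\vr$ and a suitable $b$, we see that $W<\infty$. Moreover, $W$ is a convex function of $(\vm,\Sigma,Q-P'(\vr)\vm)/\vr$, which ranges over an open convex set. Hence $W$ is continuous. In any representation of $z$ the velocities have mean $u$ and variance $\tr R/\vr$. So \eqref{W1} follows from the inequalities of Jensen and Cauchy--Schwarz.

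To prove \eqref{W2}, replace each velocity $v$ in a representation of $z$ by $v+g$, with $A=c\II$ and $b=-(d+2)cv$. This adds $\vr c\II$ to $\Sigma$ and leaves $\vm$ and $Q$ unchanged, while $\langle|v+g|^4\rangle\le|v|^4+C(c|v|^2+c^2)$.

Finally, take a representation with $\sum\lambda_i|v_i|^4<W+\alpha$. By Carath\'eodory's theorem we may assume that it has at most $N(d)$ terms, all with positive weights. Let $\lambda_1$ be the largest weight. As in \cite{DS1}, choose $j$ maximizing $\lambda_j|v_j-v_1|$, and set
\[
\bar z=\tfrac12\lambda_j\big(z_\vr(v_j)-z_\vr(v_1)\big),\qquad\ell=\tfrac12\lambda_j\big(|v_j|^4-|v_1|^4\big).
\]
Then $z+s\bar z$ is represented by the same velocities with positive weights. This gives the first two claims in \eqref{seg}. The third follows from H\"older's inequality and $\lambda_1\ge1/N$:
\[
\Big(\frac{\tr R}{\vr}\Big)^3\le\Big(\sum\lambda_i|v_i-v_1|^2\Big)^3
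\le\Big(\sum\lambda_i|v_i-v_1|\Big)^2\sum\lambda_i|v_i-v_1|^4\le C\frac{|\bar\vm|^2}{\vr^2}(1+W).\qedhere
\]
\end{proof}

\subsection{Localized plane waves}

\begin{Lemma}[Oscillatory Lemma, one wave]\label{OL1}
Let $\bar z$ be a multiple of $z_\vr(v)-z_\vr(v')$. There are a unit vector $\xi$ and $\sigma\in\R$ with the following property. For each $\chi\in C_c^\infty(\R^{1+d})$ there are smooth solutions $z_n$ of \eqref{lin}, supported in $\operatorname{supp}\chi$, such that
\[
z_n-\bar z\,\chi\cos\Theta_n\to0\ \text{ uniformly},\qquad\Theta_n=n(\xi\cdot x+\sigma t).
\]
\end{Lemma}

\begin{proof}
Take $\xi\perp v-v'$ and $\sigma=-v\cdot\xi$. Set
\[
M=\bar\Sigma+\sigma(\bar\vm\otimes\xi+\xi\otimes\bar\vm),\qquad b=\bar Q+\tfrac12\sigma(\tr\bar\Sigma)\xi.
\]
A direct computation gives $\bar\vm\cdot\xi=0$, $M\xi=0$ and $b\cdot\xi=0$. For a constant vector $c$, the field $\mathcal C_cf=c\,(\xi\cdot\nabla f)-\xi\,(c\cdot\nabla f)$ is solenoidal. With $y=-n^{-3}\mathcal C_{\bar\vm}(\chi\sin\Theta_n)$ and $f=-n^{-2}\chi\cos\Theta_n$, define
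\begin{align*}
w&=\Delta y,\\
V&=-2\partial_tDy+\big[M\Delta f-M\nabla^2f-\nabla^2f\,M+(M:\nabla^2f)\II\big],\\
Z&=-\tfrac12\partial_t\big((\tr M)\nabla f+(d-2)M\nabla f\big)+n^{-1}\mathcal C_b(\chi\sin\Theta_n).
\end{align*}
The matrix in square brackets is symmetric and divergence free. Its trace is the divergence of $(\tr M)\nabla f+(d-2)M\nabla f$. Since $\Div y=0$, the system \eqref{lin} follows. The terms in which no derivative falls on $\chi$ add up to $\bar z\chi\cos\Theta_n$, and the others are $O(1/n)$.
\end{proof}

\begin{Lemma}[Oscillatory Lemma, variable coefficients]\label{OL2}
Let $(\vr,z):(0,T)\times\Ob\to\OO$ be continuous, let $I\subset(0,T)$ be a compact interval, and let $\alpha>0$.

Then there are smooth solutions $z_n=(w_n,V_n,Z_n)$ of \eqref{lin}, supported in a fixed compact subset of $(0,T)\times\Omega$, such that $(\vr,z+z_n)$ takes values in $\OO$, $w_n\to0$ in $\Cw([0,T];L^2)$, and
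\begin{align}
\iO W(\vr,z+z_n)&\le\iO W(\vr,z)+\alpha&&\text{for all }t\in(0,T),\label{osc1}\\
\iO\frac{(\tr R(\vr,z))^3}{1+W(\vr,z)}&\le C(d)\iO\vr|w_n|^2+\alpha&&\text{for all }t\in I.\label{osc2}
\end{align}
\end{Lemma}

\begin{proof}
We use shifted time grids, following \cite{DS2}. Consider the cells $(ih-h,ih+h)\times K$, where $i\in\mathbb Z$, $\operatorname{dist}(ih,I)\le h$, and $K$ is an open cube of a grid of mesh $h$ with $\overline K\subset\Omega$.

Apply Lemma \ref{LW} with $\alpha'=\min\{1/2,\alpha/(2|\Omega|)\}$. For fixed $(\bar z,\ell)$, the conditions \eqref{seg} are open in $(\vr,z)$. By compactness and uniform continuity, for small $h$ each cell has a pair $(\bar z,\ell)$ for which \eqref{seg} holds throughout its closure. We may also assume that $\max\vr\le2\min\vr$ on each cell, and that the part of $\Omega$ outside the cubes contributes at most $\alpha/2$ to the left side of \eqref{osc2}.

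Cut each cube into two halves, one used for even $i$ and the other for odd $i$. For each cell choose a cut--off $0\le\chi\le1$ supported in the product of $(ih-h,ih+h)$ with the corresponding half. We require that $\chi=1$ on $[ih-h/2,ih+h/2]\times K'$ for a box $K'$ with $|K'|\ge|K|/4$. These cut--offs have disjoint supports. Let $z_n$ be the sum of the waves given by Lemma \ref{OL1}.

For continuous $f$, the integrals $\int f\cos\Theta_n\dd x$ and $\int f\cos2\Theta_n\dd x$ over a box tend to zero uniformly in $t$. Hence $w_n\to0$ in $\Cw([0,T];L^2)$. For large $n$, \eqref{seg} gives $(\vr,z+z_n)\in\OO$ and
\[
W(\vr,z+z_n)\le W(\vr,z)+\ell\chi\cos\Theta_n+\alpha'
\]
on each support. Integration yields \eqref{osc1} for large $n$.

Given $t\in I$, choose $i$ with $|t-ih|\le h/2$. For each cube,
\[
\int_K\vr|w_n|^2\ge\frac12|\bar\vm|^2\int_{K'}\vr-o(1)\ge\frac1{16}\int_K\vr|\bar\vm|^2-o(1),
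\]
uniformly in $t$. The last inequality in \eqref{seg} now gives \eqref{osc2} for large $n$.
\end{proof}

\subsection{From subsolutions to solutions}

We say that a symmetric matrix field $S$ \emph{represents} a vector field $F$ if
\[
\iO S:D\vp=\iO F\cdot\vp\quad\text{for all }\vp\in\TT_0.
\]
Constant multiples of $\II$ represent $0$.

We shall use the Bogovskii operator $\BB$, see \cite[Section III.3]{Ga}. It is linear, satisfies $\Div\BB f=f$, and is bounded from the functions of zero mean in $W^{k,r}_0(\Omega)$ to $W_0^{k+1,r}(\Omega;\R^d)$, for $k=0,1$ and $1<r<\infty$. We always take $r=2d$, so that $\BB f$ is continuous in $\Ob$.

\begin{Definition}
A \emph{strict subsolution} on $(0,T]$ is a pair $(U,R)$, where $U=[\vr,\vm]\in\Cw([0,T];X)$ has bounded energy and satisfies \eqref{mass},
\[
\vr,\vm,R\in C^1((0,T];C(\Ob)),\qquad\vr>0,\quad R>0\quad\text{in }(0,T]\times\Ob,
\]
and $\FF(U)+R$ represents $\partial_t\vm$ for each $t\in(0,T]$. Its \emph{augmented energy} is
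\[
\EE(t)=E(U(t))+\frac12\iO\tr R(t).
\]
\end{Definition}

\begin{Proposition}\label{CI}
Let $(U,R)$ be a strict subsolution on $(0,T]$. Let $e$ be bounded and lower semicontinuous, with $e>\EE$ on $(0,T]$. Then there are infinitely many weak solutions with initial state $U(0)$ and the profile $e$ after $0$.
\end{Proposition}

\begin{proof}
Being positive and lower semicontinuous, $e-\EE$ can be written in $(0,T)$ as a pointwise sum $\sum_{q\ge0}c_q$ with $0\le c_q\in C_c^\infty(0,T)$. Put $\EE_q=\EE+\sum_{j<q}c_j$.

We construct continuous fields $z^q=(\vm^q,\Sigma^q,Q^q)$ with $(\vr,z^q)\in\OO$ such that $[\vr,\vm^q]$ satisfies \eqref{mass}, $\Sigma^q+p(\vr)\II$ represents $\partial_t\vm^q$, and
\begin{equation}\label{it}
\iO\Big[\tfrac12\tr\Sigma^q+P(\vr)\Big]=\EE_q,\qquad
\partial_t\Big[\tfrac12\tr\Sigma^q+P(\vr)\Big]+\Div Q^q=\frac{\EE_q'}{|\Omega|},\qquad Q^q|_{\partial\Omega}=0.
\end{equation}
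Start with $\vm^0=\vm$ and $\Sigma^0=\vm\otimes\vm/\vr+R$, and solve \eqref{it} for $Q^0$ by means of $\BB$.

Fix $\beta>0$ and compact intervals $I_q$ increasing to $(0,T)$. Given $z^q$, let $\hat z^q$ be obtained by adding $2c_q(d|\Omega|)^{-1}\II$ to $\Sigma^q$. Apply Lemma \ref{OL2} to $\hat z^q$ with $I=I_q$ and $\alpha=2^{-q}$, and put $z^{q+1}=\hat z^q+z_n$. All the listed properties pass to $z^{q+1}$. We take $n$ so large that $w^q=\vm^{q+1}-\vm^q$ satisfies
\begin{equation}\label{orth}
\sup_t\|w^q\|_{W^{-1,2}}\le\beta2^{-q},\qquad
\sup_t\Big|\iO\frac{w^q\cdot\vm^j}{\vr}\Big|\le2^{-q}\quad\text{for all }j\le q.
\end{equation}

Let $I\subset(0,T)$ be compact. On $I\times\Ob$ the density lies between two positive constants. By \eqref{W2} and \eqref{osc1}, the functions $N_q(t)=\iO(1+W(\vr,z^q))$ satisfy $N_{q+1}\le(1+C_Ic_q)N_q+2^{-q}$ on $I$. Since $\sum c_q$ is bounded,
\begin{equation}\label{Wb}
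\sup_q\,\sup_{t\in I}\iO\big[W(\vr,z^q)+W(\vr,\hat z^q)\big]<\infty.
\end{equation}

Fix $t\in I$, and let $\|\cdot\|$ be the norm of $L^2(\Omega;{\rm d}x/\vr(t))$. By \eqref{it} the sequence $\|\vm^q\|$ is bounded. By \eqref{orth},
\[
\|\vm^{q+1}\|^2=\|\vm^q\|^2+\|w^q\|^2+O(2^{-q}),\qquad
\|\vm^q-\vm^j\|^2=\|\vm^q\|^2-\|\vm^j\|^2+O(2^{-j})\quad(q>j).
\]
Thus $\|\vm^q\|$ converges, $\|w^q\|\to0$, and $\vm^q(t)$ has a limit $\tilde\vm(t)$ in $L^2$. From \eqref{osc2}, \eqref{Wb} and H\"older's inequality we get
\[
\iO\tr R(\vr,z^q)\le\iO\tr R(\vr,\hat z^q)\to0.
\]
Hence $\Sigma^q(t)\to\tilde\vm\otimes\tilde\vm/\vr$ in $L^1$, and $E([\vr,\tilde\vm](t))=\lim\EE_q(t)=e(t)$.

By \eqref{W1} and \eqref{Wb}, $\vm^q(t)$ is bounded in $L^4$, so it converges in $L^3$. Using \eqref{W1} again and $\vr P'=P+p$, we see that $Q^q(t)$ converges in $L^1$ to the energy flux of $[\vr,\tilde\vm]$. All these bounds are uniform in $t\in I$. Dominated convergence therefore gives \eqref{mass}, \eqref{mom} and \eqref{local}.

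By \eqref{orth}, $\tilde\vm-\vm=\sum w^q$ belongs to $C([0,T];W^{-1,2})$, vanishes at $t=0,T$, and has norm at most $2\beta$. As the energy is bounded, $[\vr,\tilde\vm]\in\Cw([0,T];X)$. Finally, $\tilde\vm\ne\vm$ because $e>E(U)$. Letting $\beta\to0$, we obtain infinitely many solutions.
\end{proof}

\section{Regularization lemma}\label{R}

We now construct strict subsolutions with a given initial state and with little loss of energy.

\subsection{Test functions with one--sided bounds}

Let $\delta=\operatorname{dist}(\cdot,\partial\Omega)$. Fix $r_0>0$ such that $\delta$ is $C^2$ in the \emph{collar} $\{x\in\Ob\mid\delta(x)\le2r_0\}$, and the collar is parametrized by $x=y-s\vn(y)$ with $y\in\partial\Omega$, $s=\delta(x)$; see \cite[Section 14.6]{GT}.

Let $\KK=\{k\in\TT_0\mid Dk=0\}$ be the space of infinitesimal rigid motions tangent to $\partial\Omega$, and let $\Pi$ be the $L^2$--orthogonal projection onto $\KK$. Define
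\begin{align*}
\TT_1&=\big\{\vp\in C^1(\Ob;\R^d)\ \big|\ D\vp\le\II,\ \ \vp\cdot\vn|_{\partial\Omega}\ge0\big\},\\
\widetilde\TT_1&=\big\{\vp\in L^1(\Omega;\R^d)\ \big|\ D\vp\le\II\text{ in }\mathcal D'(\Omega),\ \ \vp\cdot\nabla\delta\le\delta\text{ a.e. in the collar}\big\}.
\end{align*}
Along the normals, $\partial_s(\vp\cdot\nabla\delta)=D\vp:\nabla\delta\otimes\nabla\delta$. Hence $\TT_1\subset\widetilde\TT_1$, and both sets are invariant under addition of elements of $\KK$.

\begin{Lemma}\label{bound}
There is $C_\Omega$ such that $\|\vp-\Pi\vp\|_{L^\infty}\le C_\Omega$ for all $\vp\in\widetilde\TT_1$.
\end{Lemma}

\begin{proof}
For $x\in\Omega$ put $x'=x$ if $\delta(x)\ge r_0$, and $x'=x+(r_0-\delta(x))\nabla\delta(x)$ otherwise. Then $x\in B=B(x',r_0)\subset\Omega$, and $\vp(x)\cdot(x'-x)\le r_0^2$ for a.a.\ $x$. Mollification shows that $(\vp(y)-\vp(x))\cdot(y-x)\le|y-x|^2$ for Lebesgue points $x,y\in B$. Consequently
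\[
-\vp(x)\cdot(y-x')\le5r_0^2+2r_0|\vp(y)|.
\]
Integrating the positive part over $y\in B$ gives $\|\vp\|_{L^\infty}\le C(1+\|\vp\|_{L^1})$.

Suppose now that $\vp_j\in\widetilde\TT_1$, $\Pi\vp_j=0$ and $L_j=\|\vp_j\|_{L^1}\to\infty$. The fields $\psi_j=\vp_j/L_j$ are bounded in $L^\infty$. The measures $\II/L_j-D\psi_j$ are non--negative, and they are locally bounded, as one sees by testing their traces with a cut--off. On a ball, fields bounded in $L^1$ whose symmetric gradients are bounded measures form a precompact set in $L^1$, see \cite[Chapter II]{Te}. So a subsequence converges in $L^1(\Omega)$ to a field $\psi$ with
\[
\|\psi\|_{L^1}=1,\qquad\Pi\psi=0,\qquad D\psi\le0,\qquad\psi\cdot\nabla\delta\le0\ \text{ in the collar}.
\]
Let $g$ be smooth and non--decreasing, with $g=0$ near $0$ and $g=1$ on $[r_0,\infty)$. Then
\[
0\ge\langle\Div\psi,g(\delta)\rangle=-\iO g'(\delta)\,\psi\cdot\nabla\delta\ge0.
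\]
Thus $\Div\psi=0$, whence $D\psi=0$, and $\psi\cdot\nabla\delta=0$ near $\partial\Omega$. This means $\psi\in\KK$, a contradiction.
\end{proof}

\begin{Lemma}\label{layer}
There is $\Lambda=\Lambda(\Omega)\ge1$ such that each $\vp\in\TT_1$ is the limit in $C^1_{\rm loc}(\Omega)$ of a uniformly bounded sequence $\vp_j\in\TT_0$ with $D\vp_j\le\Lambda\II$. Moreover,
\begin{equation}\label{fatou}
\limsup_{j\to\infty}\iO S:D\vp_j\le\iO S:D\vp\quad\text{for all integrable }S\ge0.
\end{equation}
\end{Lemma}

\begin{proof}
We may assume $\Pi\vp=0$, so that $|\vp|\le C_\Omega$. Fix $N\in C^1(\Ob;\R^d)$ equal to $-\nabla\delta$ near $\partial\Omega$. For small $\alpha,\lambda>0$ put
\[
\psi=(\vp+\alpha N)\cdot N,\qquad g=(1-\delta/\lambda)_+^2,\qquad\vp_{\alpha,\lambda}=\vp+\alpha N-g\psi N\in\TT_0.
\]
If $\lambda$ is small in terms of $\alpha$, then $\psi\ge\alpha/2$ on the support of $g$. Since $\nabla g=2\lambda^{-1}\sqrt g\,N$, we get for $|\xi|=1$
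\[
\xi\cdot D\vp_{\alpha,\lambda}\,\xi\le C(\Omega)+g\Big(|\nabla\psi||N\cdot\xi|-\frac\alpha\lambda(N\cdot\xi)^2\Big)
\le C(\Omega)+\frac{\lambda}{4\alpha}\|\nabla\psi\|^2_{L^\infty}.
\]
Let $\alpha\to0$ with $\lambda=\lambda(\alpha)$ small enough. Inequality \eqref{fatou} is Fatou's lemma for $S:(\Lambda\II-D\vp_j)$.
\end{proof}

\subsection{Positive stresses}

Let $Y=\{F\in L^{2d}(\Omega;\R^d)\mid\Pi F=0\}$. Note that a field which is represented by some stress is orthogonal to $\KK$. Part (ii) below is a variant of the duality between monotone maps and positive stresses, cf.\ \cite{CW}.

\begin{Lemma}\label{stress}
\begin{itemize}
\item[(i)] There is a bounded linear operator $\mathcal L:Y\to C(\Ob;\R^{d\times d}_{\rm sym})$ such that $\mathcal LF$ represents $F$.
\item[(ii)] Let $F\in Y$ and suppose that $\iO F\cdot\vp<r$ for all $\vp\in\widetilde\TT_1$ with $\Pi\vp=0$. Then $F$ is represented by some $R\in C(\Ob;\R^{d\times d}_{\rm sym})$ with $R>0$ in $\Ob$ and $\iO\tr R<r$. In particular, this holds for any $r>C_\Omega\|F\|_{L^1}$.
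\end{itemize}
\end{Lemma}

\begin{proof}
(i) An infinitesimal rigid motion is orthogonal to all gradients exactly when it lies in $\KK$. Hence there is $f\in C^1(\Ob)$, depending linearly and continuously on $F$, such that $F+\nabla f$ is orthogonal to all infinitesimal rigid motions. Since $f\II$ represents $-\nabla f$, we may assume that $F$ itself has this property.

Put $M_{ij}=-(\BB F_i)_j$, so that $\iO M:\nabla\vp=\iO F\cdot\vp$ for all $\vp\in C^1(\Ob;\R^d)$. Testing with rotations shows that the antisymmetric part $A$ of $M$ has zero mean. With $B_{ijk}=(\BB A_{ij})_k$, the classical Belinfante correction
\[
M_{ij}-\sum_k\partial_k\big(B_{ijk}-B_{ikj}-B_{jki}\big)
\]
is symmetric and lies in $W_0^{1,2d}$. It has the same divergence as $M$, because the bracket is antisymmetric in $j,k$.

(ii) Taking $\vp=0$ shows $r>0$. Let $\mathcal C\subset Y$ be the set of fields having a representation of the required kind. It is convex, contains $0$, and is open by (i). If $F\notin\mathcal C$, the Hahn--Banach theorem gives $\vp\in(L^{2d})^*\subset L^1$ with
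\[
\iO F'\cdot\vp<\iO F\cdot\vp=r\quad\text{for all }F'\in\mathcal C.
\]
We may assume $\Pi\vp=0$. By scaling and adding small multiples of $\II$, it follows that
\begin{equation}\label{sep}
\iO F'\cdot\vp\le\iO\tr R\quad\text{whenever a continuous }R\ge0\text{ represents }F'\in Y.
\end{equation}
Smooth compactly supported $R$ give $D\vp\le\II$.

Next let $g\ge0$ be continuous, with compact support in the interior of the collar. Write ${\rm d}x=j(y,s)\dd s\dd y$ there, and put
\[
R=f\,\nabla\delta\otimes\nabla\delta,\qquad f(y,s)=\frac1{j(y,s)}\int_s^{2r_0}(gj)(y,s')\dd s'.
\]
Integration by parts in $s$ shows that $R$ represents $g\nabla\delta$ and that $\iO\tr R=\iO g\delta$. By \eqref{sep}, $\vp\cdot\nabla\delta\le\delta$ in the collar. Thus $\vp\in\widetilde\TT_1$, contrary to the hypothesis. The last assertion follows from Lemma \ref{bound}.
\end{proof}

\subsection{Relaxed solutions}

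Let $\kappa\ge\kappa_0:=\max\{2,d(\gamma-1)\}$. For $D\vp\le\II$ define
\begin{equation}\label{J}
J_\vp(U)=\kappa E(U)-\iO\FF(U):D\vp
=\iO\frac{\vm\otimes\vm}{\vr}:\Big(\frac\kappa2\II-D\vp\Big)+\iO p(\vr)\Big(\frac{\kappa}{\gamma-1}-\Div\vp\Big).
\end{equation}
Both terms on the right are non--negative, convex, and weakly lower semicontinuous on sets of bounded energy. The choice $\vp(x)=x$ gives the non--negative convex functional
\[
G(U)=\kappa E(U)-\iO\tr\FF(U).
\]
The next definition is close to the energy--variational solutions of \cite{EL}. The difference is that the test functions may point out of $\Omega$.

\begin{Definition}
A \emph{$\kappa$--relaxed solution} is a pair $(U,H)$, where $U:[0,\infty)\to X$ is a weakly continuous curve of states with bounded energy satisfying \eqref{mass}, $H:[0,\infty)\to\R$ is non--increasing and right--continuous, and
\begin{equation}\label{rel}
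\ddt\iO\vm\cdot\vp+J_\vp(U)\le\kappa H\quad\text{in }\mathcal D'(0,\infty),\text{ for all }\vp\in\TT_1.
\end{equation}
\end{Definition}

We record some immediate consequences.
\begin{itemize}
\item Taking $\vp=0$ and using lower semicontinuity gives $E(U(t))\le H(t)$ for all $t$. Taking arbitrary $\vp\in\KK$ shows that $\Pi\vm$ is constant.
\item If $E(U)=H$ on an interval, then \eqref{mom} holds there, since all small multiples of a field in $\TT_0$ belong to $\TT_1$.
\item Countable convex combinations of relaxed solutions with uniformly bounded $H$ are relaxed solutions. So are concatenations, as long as $H$ remains non--increasing.
\end{itemize}
In addition, Lemma \ref{layer} with $S=\FF(U)+R$ shows that any strict subsolution satisfies
\begin{equation}\label{subrel}
\ddt\iO\vm\cdot\vp+J_\vp(U)\le\kappa E(U)+\iO\tr R\quad\text{for all }\vp\in\TT_1.
\end{equation}
For the same reason, any weak solution satisfies \eqref{subrel} with $R=0$.

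\begin{Lemma}\label{gal}
Let $\kappa=\Lambda\kappa_0$. Every state $U_0$ is the initial value of a $\kappa$--relaxed solution with $H\equiv E(U_0)$.
\end{Lemma}

\begin{proof}
Take increasing finite dimensional spaces $X_n\subset\TT_0$ whose union is dense in the $C^1$ norm, and positive $\vr_{0,n}\in C(\Ob)$ converging to $\vr_0$ in $L^\gamma$. We seek $U_n=[\vr_n,\vr_nu_n]$ with $u_n(t)\in X_n$ and $\vr_n(0)=\vr_{0,n}$ that satisfies \eqref{mass} and, for all $\vp\in X_n$,
\[
\iO\vr_nu_n(t)\cdot\vp=\iO\sqrt{\vr_{0,n}}\,\frac{\vm_0}{\sqrt{\vr_0}}\cdot\vp
+\int_0^t\!\!\iO\Big[\FF(U_n):D\vp-\frac1nu_n\cdot\vp\Big].
\]
A velocity $v\in C([0,t_0];X_n)$ determines by characteristics a positive continuous density, which depends continuously on $v$. Using this density on both sides and $v$ on the right defines a new velocity. For small $t_0$ this map sends a ball into an equi--Lipschitz subset of itself, and Schauder's theorem gives a local solution. Testing with $u_n$ yields
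\[
E(U_n(t))+\frac1n\int_0^t\|u_n\|_{L^2}^2=E(U_n(0))\le E(U_0)+o(1).
\]
For fixed $n$, this bounds $\int\|u_n\|_{C^1}\dd t$ on bounded intervals, and hence bounds $\vr_n$, $1/\vr_n$ and $u_n$. So the solution is global.

The term $u_n/n$ tends to zero in $L^2((0,\infty)\times\Omega)$. By the Arzel\`a--Ascoli theorem, a subsequence converges in $\Cw([0,T];X)$, for each $T$, to a curve $U$ satisfying \eqref{mass} and $U(0)=U_0$. Lower semicontinuity of \eqref{J}, with $\kappa_0$ in place of $\kappa$, gives
\[
\ddt\iO\vm\cdot\vp-\iO\FF(U):D\vp\le\kappa_0\big(E(U_0)-E(U)\big)
\]
for $\vp\in\bigcup X_n$ with $D\vp\le\II$. By density this holds for all $\vp\in\TT_0$ with $D\vp\le\II$. Apply it to the fields $\vp_j/\Lambda$ of Lemma \ref{layer} and use \eqref{fatou}.
\end{proof}

\subsection{Regularization with fixed initial state}

\begin{Lemma}[Regularization Lemma]\label{reg}
Let $\kappa\ge\kappa_0$ and let $(U,H)$ be a $\kappa$--relaxed solution. Let $T<\infty$, and let $\zeta:(0,T]\to(0,\infty)$ be lower semicontinuous.

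Then there are strict subsolutions $(U_n,R_n)$ on $(0,T]$ such that $U_n(0)=U(0)$, $U_n\to U$ in $\Cw([0,T];X)$, and
\[
E(U_n(t))+\frac1\kappa\iO\tr R_n(t)<H(t)+\zeta(t)\quad\text{for all }t\in(0,T].
\]
\end{Lemma}

The proof occupies the rest of this section. Decreasing $\zeta$, we may assume that it is small, continuous and non--decreasing, with $\zeta(0+)=0$. We shall construct one strict subsolution with the bound $H+C\zeta$. Here and below, $C$ does not depend on $t$ or $\zeta$. The symbol $c(t)$ denotes a positive continuous function on $(0,T]$ determined by the objects already constructed.

By a \emph{scale} we mean a function $h\in C^\infty(0,T]$ with $h,h',h''>0$, and we write $[h]=h+h'+h''$. There are scales with $[h]$ below any given positive continuous function on $(0,T]$: integrate twice from $0$ a sufficiently small positive smooth function.

\subsubsection{Averaging in time}

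Choose a scale with $[h]\le\zeta$. For $\lambda\in(1,2)$ put
\[
t_\lambda=t+\lambda h(t),\qquad U_\lambda(t)=[\vr(t_\lambda),\ t_\lambda'\,\vm(t_\lambda)].
\]
These curves satisfy \eqref{mass}. As $t_\lambda'\ge1$, formula \eqref{J} gives $J_\vp(U_\lambda(t))\le(t'_\lambda)^2J_\vp(U(t_\lambda))$. Thus \eqref{rel} implies
\[
\ddt\iO\vm_\lambda\cdot\vp+J_\vp(U_\lambda)\le\kappa H(t_\lambda)+C\zeta\,(1+\|\vp\|_{L^\infty}).
\]
Let $U^1$ be the average of $U_\lambda$ with respect to a probability density in $C_c^\infty(1,2)$. The substitution $s=t_\lambda$ shows that $U^1\in C^\infty((0,T];X)$. Likewise, the average of $H(t_\lambda)$ is continuous in $t$, and it does not exceed $H(t)$. By Jensen's inequality and lower semicontinuity in $t$,
\begin{equation}\label{s1}
\iO\partial_t\vm^1\cdot\vp+J_\vp(U^1)\le\kappa H+C\zeta\,(1+\|\vp\|_{L^\infty})
\quad\text{for all }t\in(0,T],\ \vp\in\TT_1.
\end{equation}
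Since $\Pi\vm$ is constant, we also have $|\Pi\partial_t\vm^1|\le C\zeta$.

\subsubsection{Averaging in space}

In this step we write $U^1=[\vr,\vm]$ and $u=\vm/\vr$. For a smooth family of diffeomorphisms $\Psi(t,\cdot)$ of $\R^d$ mapping $\Omega$ into itself, define the transported state $U_\Psi$ by
\[
\vr_\Psi\circ\Psi=\frac{\vr}{\det\nabla\Psi},\qquad
\vm_\Psi\circ\Psi=\frac{\nabla\Psi\,\vm+\vr\,\partial_t\Psi}{\det\nabla\Psi},
\]
and by zero outside $\Psi(t,\Omega)$. It satisfies \eqref{mass}. Given a $C^1$ field $\vp$, put $\psi=\nabla\Psi^T\vp(\Psi)$. Then $\iO\vm_\Psi\cdot\vp=\iO[\vm\cdot\psi+\vr\,\partial_t\Psi\cdot\vp(\Psi)]$. Differentiating and using \eqref{mass}, we obtain
\begin{equation}\label{push}
\begin{split}
\ddt\iO\vm_\Psi\cdot\vp-\iO\frac{\vm_\Psi\otimes\vm_\Psi}{\vr_\Psi}:D\vp
={}&\iO\partial_t\vm\cdot\psi-\iO\frac{\vm\otimes\vm}{\vr}:D\psi\\
&+\iO\vr\,\big(\partial_t^2\Psi+2\nabla\partial_t\Psi\,u+\nabla^2\Psi[u,u]\big)\cdot\vp(\Psi).
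\end{split}
\end{equation}

Fix $\nu\in C_c^\infty(\R^d;\R^d)$ with $\nu\cdot\vn\ge2$ on $\partial\Omega$. For a small scale $\ep$ and $|b|\le1$ take
\[
\Psi(t,x)=x+\ep(t)\,(b-\nu(x)).
\]
This map sends $\Ob$ into $\{x\in\Omega\mid\delta(x)\ge\ep/2\}$.

Fix $t$. Let $\vp$ be a mollification, with radius less than $\ep(t)/8$, of a field in $\widetilde\TT_1$ orthogonal to $\KK$. On $\{\delta\ge\ep/4\}$ we have $|\vp|\le C_\Omega$ and $D\vp\le\II$. In the part of this set where $\delta\le r_0$, we also have $\vp\cdot\nabla\delta\le\delta+C\ep$. As $\nabla\delta$ is Lipschitz in the collar, it follows that
\[
\psi\cdot\vn\ge-C\ep\ \text{ on }\partial\Omega,\qquad D\psi=\nabla\Psi^T\,D\vp(\Psi)\,\nabla\Psi+O(\ep).
\]
Hence, for suitable $C_1$ and $C_2$ depending only on $\Omega$ and $\nu$,
\[
\hat\psi:=\frac{\psi+C_1\ep\nu}{1+C_2\ep}\in\TT_1,\qquad
(1+C_2\ep)(\II-D\hat\psi)\ge\nabla\Psi^T\big(\II-D\vp(\Psi)\big)\nabla\Psi\ge0.
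\]
Taking traces gives
\begin{equation}\label{press}
\iO p(\vr_\Psi)(d-\Div\vp)\le(1+C\ep)\iO p(\vr)(d-\Div\hat\psi).
\end{equation}
There is no uniform lower bound on $D\hat\psi$. However, \eqref{s1} bounds the two non--negative quantities that we need:
\begin{equation}\label{L}
\iO\frac{\vm\otimes\vm}{\vr}:(\II-D\hat\psi)+\iO p(\vr)(d-\Div\hat\psi)
\le J_{\hat\psi}(U^1)\le C\big(1+\|\partial_t\vm\|_{L^1}\big)\le c(t).
\end{equation}

Insert $\psi=(1+C_2\ep)\hat\psi-C_1\ep\nu$ in \eqref{push}. The last integral there is $O([\ep])$, and so are the differences between the kinetic energies and between the potential energies of $U_\Psi$ and $U^1$. With \eqref{press} and \eqref{L} we arrive at
\begin{equation}\label{s2}
\ddt\iO\vm_\Psi\cdot\vp+J_\vp(U_\Psi)\le\iO\partial_t\vm\cdot\hat\psi+J_{\hat\psi}(U^1)+c(t)[\ep]\le\kappa H+C\zeta,
\end{equation}
provided that the scale $\ep$ is small enough. This choice does not depend on $b$, on $\vp$, or on the mollification radius.

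Let $\langle\cdot\rangle$ be the average in $b$ with respect to a smooth probability density $\omega$ compactly supported in the unit ball. Put $U^2=\langle U_\Psi\rangle$ and $S_0=\langle\FF(U_\Psi)\rangle$. Then
\[
\vr^2(t,y)=\ep^{-d}\iO\omega\Big(\frac{y-x}{\ep}+\nu(x)\Big)\vr(t,x)\dd x,
\]
where the superscript is an index. There are analogous formulas for $\vm^2$ and $S_0$, because $\nabla\Psi$ does not depend on $b$ and $\partial_t\Psi=\ep'(y-x)/\ep$ at $y=\Psi(t,x)$. Therefore $U^2$ is smooth in $(0,T]\times\Ob$, and $U^2(t),S_0(t)\in C_c^\infty(\Omega)$. By Jensen's inequality,
\[
S_0\ge\FF(U^2),\qquad\iO\tr S_0+G(U^2)\le\kappa\langle E(U_\Psi)\rangle.
\]

Put $f=\Pi\partial_t\vm^2$. Differentiating the formula for $\iO\vm_\Psi\cdot k$, $k\in\KK$, we see that $|f-\Pi\partial_t\vm^1|\le c(t)[\ep]$. So we may assume $|f|\le C\zeta$.

Now average \eqref{s2}, integrate by parts, and let the mollification radius tend to zero. For all $\vp\in\widetilde\TT_1$ with $\Pi\vp=0$ this gives
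\[
\iO\big(\partial_t\vm^2+\Div S_0-f\big)\cdot\vp\le\kappa H+C\zeta-\kappa\langle E(U_\Psi)\rangle.
\]
The field in parentheses belongs to $Y$. Add to $S_0$ the stress provided by Lemma \ref{stress}(ii). We conclude that $U^2$ has the following property.
\begin{itemize}
\item[(P)] For each $t\in(0,T]$ there are $S$ and $f$, continuous in $\Ob$, such that $S$ represents $\partial_t\vm(t)-f$ and
\[
S\ge\FF(U(t)),\qquad\iO\tr S+G(U(t))\le\kappa H(t)+C\zeta(t),\qquad\|f\|_{L^1}\le C\zeta(t).
\]
\end{itemize}

\subsubsection{Restoring the angular momentum}

We next make $\Pi\vm$ constant again. If $\KK=\{0\}$, simply set $U^3=U^2$. Otherwise, place the origin at the barycenter of $\Omega$. The flow of a field in $\KK$ preserves $\Omega$ and so fixes the origin. Thus $\KK=\{x\mapsto Ax\mid A\in\mathfrak g\}$, where $\mathfrak g$ is the Lie algebra of the compact group $\mathfrak G=\{O\in SO(d)\mid O\Omega=\Omega\}$.

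Write $U^2=[\vr,\vm]$. This curve tends weakly to $U(0)$ as $t\to0$, and we give it this value at $t=0$. For $B\in\mathfrak g$ put $\ell_t(B)=\iO\vm(t)\cdot Bx$. By (P) and the monotonicity of $\zeta$,
\[
|\partial_t\ell_t|+|\ell_t-\ell_0|\le C\zeta(t).
\]
For $O\in\mathfrak G$ define $A=A(t,O)\in\mathfrak g$ by
\begin{equation}\label{rot}
\iO\vr(t)\,Ax\cdot Bx\dd x=\ell_0(OBO^T)-\ell_t(B)\quad\text{for all }B\in\mathfrak g.
\end{equation}
The bilinear form on the left is uniformly positive definite. Indeed, for $|A|=1$ the set $\{x\in\Omega\mid|Ax|<\alpha\}$ has measure $O(\alpha)$. By the $L^\gamma$ bound, it carries at most half of the mass if $\alpha$ is small. The time derivative of the form is bounded by \eqref{mass}.

Solve $O'=OA(t,O)$, $O(0)=\II$, in $\mathfrak G$, and write $A(t)=A(t,O(t))$. The solution is smooth for $t>0$. Since $|A|\le C(\zeta+|O-\II|)$, Gronwall's lemma and differentiation of \eqref{rot} give
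\[
|O-\II|+|A|+|A'|\le C\zeta.
\]
Let $U^3$ be the state $U^2$ transported by $\Psi(t,x)=O(t)x$. Equation \eqref{rot} says that $\iO\vm^3\cdot Bx=\ell_0(B)$ for all $B\in\mathfrak g$. So $\Pi\vm^3$ is constant. By \eqref{push}, $U^3$ has property (P) with
\begin{align*}
S^3(Ox)&=O\big(S+\vm\otimes Ax+Ax\otimes\vm+\vr\,Ax\otimes Ax\big)O^T,\\
f^3(Ox)&=O\big(f+2A\vm+\vr\,(A'+A^2)x\big).
\end{align*}
Here we used that $S-\FF(U)$ is merely rotated and that the energy changes by at most $C|A|$.

\subsubsection{Removing the vacuum}

Write $U^3=[\vr,\vm]$ and let $\bar\vr>0$ be the mean of $\vr$. For a scale $\vartheta$ put $\theta=\vartheta^2$ and
\[
g=\theta'\,({\rm Id}-\Pi)\BB(\vr-\bar\vr)+\theta\,\Pi\vm,\qquad
U^4=(1-\theta)U^3+\theta\,[\bar\vr,\ g/\theta].
\]
We have $\Div g=\theta'(\vr-\bar\vr)$ and $g\cdot\vn=0$, so $U^4$ satisfies \eqref{mass}. Moreover, $U^4\in C^\infty((0,T];C(\Ob))$, its density is positive, and $\Pi\vm^4=\Pi\vm$ is constant.

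Since $(\theta')^2/\theta=4(\vartheta')^2$, a sufficiently small scale $\vartheta$ gives, uniformly in $\Ob$,
\[
\theta+|g|+|\partial_tg|+|\theta'\vm|+\theta\,\big|\FF([\bar\vr,g/\theta])\big|\le c(t)[\vartheta]\le\zeta.
\]
By the convexity of $\FF$ and $G$, the curve $U^4$ has property (P) with
\[
S^4=(1-\theta)S^3+\zeta\II,\qquad f^4=(1-\theta)f^3-\theta'\vm+\partial_tg.
\]

\subsubsection{Choice of the Reynolds stress}

Fix $t\in(0,T]$. Now $\Pi f^4=\Pi\partial_t\vm^4=0$, so Lemma \ref{stress}(ii) applies to $f^4$. Adding the resulting stress to $S^4$, we find a continuous $S_t$ that represents $\partial_t\vm^4(t)$ and satisfies
\begin{equation}\label{fin}
S_t>\FF(U^4(t))\ \text{ in }\Ob,\qquad\iO\tr S_t+G(U^4(t))<\kappa H(t)+C\zeta(t).
\end{equation}
The field $S_t+\mathcal L\big(\partial_t\vm^4(s)-\partial_t\vm^4(t)\big)$ is smooth in $s$ and represents $\partial_t\vm^4(s)$. It satisfies \eqref{fin} at all times $s$ near $t$, because $H$ is lower semicontinuous. Glue these fields by a locally finite smooth partition of unity on $(0,T]$. Call the result $S$, and put $R=S-\FF(U^4)>0$. Then
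\[
\kappa E(U^4)+\iO\tr R=\iO\tr S+G(U^4)<\kappa H+C\zeta.
\]

Finally, let $\phi\in C_c^\infty(\Omega;\R^{1+d})$. By \eqref{mass} and \eqref{rel}, the function $t\mapsto\iO U\cdot\phi$ is Lipschitz. Each of the four modifications changes its value at time $t$ by at most $C(\phi)\zeta(t)$, and the energy remains bounded. Thus $(U^4,R)$ is a strict subsolution with initial state $U(0)$. Running the construction with $\zeta/n$ in place of $\zeta$, for large $n$, proves Lemma \ref{reg}.

\section{Applications}\label{A}

\subsection{Subsolutions with almost optimal energy}

If $\kappa>2$, Lemma \ref{reg} does not directly give a good bound on $\EE$. We keep the stress small by restarting whenever a fixed amount of energy has been lost. For restarting arguments in the class of dissipative solutions, see \cite{BFH}.

\begin{Proposition}\label{near}
Let $\gamma>1$. For any state $U_0$, any $T<\infty$ and any $\ep>0$, there is a strict subsolution on $(0,T]$ with initial state $U_0$ and $\EE\le E_0+\ep$.
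\end{Proposition}

\begin{proof}
Let $\kappa=\Lambda\kappa_0$, $\alpha>0$, $E_j=E_0-j\alpha$ and $s_0=0$. Suppose that we have reached a state of energy $E_j$ at a time $s_j<T$. Lemmas \ref{gal} and \ref{reg} give a strict subsolution on $(s_j,T]$ that starts from this state and satisfies
\[
E(U)+\kappa^{-1}\iO\tr R<E_j+\alpha.
\]
The function $E(U)$ is continuous on $(s_j,T]$, and its lower limit at $s_j$ is at least $E_j$. Follow this subsolution up to the first time $s_{j+1}>s_j$ at which $E(U)=E_{j+1}$, or up to $s_{j+1}=T$ if there is no such time. As the energy is positive, $T$ is reached in finitely many steps.

Let $U$ be the concatenated curve, and put $H=E_j+\alpha$ on $[s_j,s_{j+1})$. Continue $(U,H)$ for $t\ge T$ by Lemma \ref{gal}. By \eqref{subrel} this is a $\kappa$--relaxed solution. With $H(0-)=H(0)$, we have
\begin{equation}\label{tight}
E(U(t))\ge H(t-)-2\alpha\quad\text{for all }t\in[0,T].
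\end{equation}

Apply Lemma \ref{reg} to $(U,H)$ with $\zeta=\alpha$. For large $n$ we have $E(U_n)\ge H-3\alpha$ on $[0,T]$. Otherwise there would be a subsequence and times $t_n\to t$ with
\[
E(U(t))\le\liminf E(U_n(t_n))\le H(t-)-3\alpha,
\]
contradicting \eqref{tight}. Hence $\iO\tr R_n\le4\kappa\alpha$, and the augmented energy is at most $E_0+2\alpha+2\kappa\alpha$. It remains to choose $\alpha$ small.
\end{proof}

Propositions \ref{near} and \ref{CI} prove the first assertion of Theorem \ref{T1}.

Suppose now that $\gamma\le1+2/d$, which means $\kappa_0=2$. Take the subsolutions of Proposition \ref{near} with $T=n$ and $\ep=1/n$. By \eqref{subrel} they satisfy \eqref{rel} on $(0,n)$, with $\kappa=2$ and $H=E_0+1/n$. Their stresses are bounded in $L^1(\Omega)$ uniformly in time, so a subsequence converges in $\Cw([0,T];X)$ for each $T$. Lower semicontinuity of $J_\vp$ shows that
\begin{equation}\label{two}
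\text{every state }U_0\text{ is the initial value of a $2$--relaxed solution with }H\equiv E(U_0).
\end{equation}
Apply Lemma \ref{reg} to this solution with $\zeta=e-E_0$, and then Proposition \ref{CI}. This completes the proof of Theorem \ref{T1}.

\subsection{The critical time}

Let $\gamma\le1+2/d$. Denote by $\mathcal A$ the set of all curves $U$ with $U(0)=U_0$ such that $(U,E_0)$ is a $2$--relaxed solution. This set is convex, and it is non--empty by \eqref{two}. By \eqref{subrel} and \eqref{two}, every weak solution on $[0,T]$ satisfying \eqref{adm2} extends to an element of $\mathcal A$. Define
\[
T^*=\inf\big\{t\ge0\ \big|\ E(U(t))<E_0\text{ for some }U\in\mathcal A\big\},\qquad\inf\emptyset=\infty.
\]

\emph{Proof of Theorem \ref{T2}(b).} For $t<T^*$, all elements of $\mathcal A$ have energy $E_0$, so they are weak solutions up to $T^*$. If $U,\widetilde U\in\mathcal A$, their midpoint also has energy $E_0$ for $t<T^*$. Strict convexity of $P$ forces $\vr=\widetilde\vr$, and then strict convexity of the kinetic energy in $\vm$ forces $\vm=\widetilde\vm$. If $T^*$ is finite, weak continuity extends the equality to $t=T^*$.

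\medskip
\emph{Proof of Theorem \ref{T2}(c).} Choose $U_j\in\mathcal A$ and $t_j\ge T^*$, $j\ge1$, such that $t_j\to T^*$ and $E(U_j(t_j))<E_0$. Restart $U_j$ at $t_j$ by means of \eqref{two}. This gives $2$--relaxed solutions $(U_j,H_j)$ with $H_j=E_0$ on $[0,t_j)$ and $H_j=E(U_j(t_j))$ on $[t_j,\infty)$. The combination
\[
(U,H)=\sum_{j\ge1}2^{-j}(U_j,H_j)
\]
is a $2$--relaxed solution. It agrees with the solution from (b) on $[0,T^*]$, and $H<E_0$ on $(T^*,\infty)$. The function
\[
H_*(t)=\frac1{t-T^*}\int_{T^*}^tH(s)\dd s
\]
is continuous and non--increasing, and $0<H\le H_*<E_0$ on $(T^*,\infty)$.

Given $e>H_*$, apply Lemma \ref{reg} with initial time $T^*$, $\kappa=2$ and $\zeta=e-H_*$. We obtain a strict subsolution on $(T^*,T]$ that starts from $U(T^*)$ and has $\EE<e$. Proposition \ref{CI} yields the required extensions.

\medskip
\emph{Proof of Theorem \ref{T2}(a).} From every state there issues a weak solution with constant energy on some interval $[0,t_0)$, $t_0>0$. If $T^*>0$, this follows from the proof of (b). If $T^*=0$, it follows from (c) with $e\equiv E_0$.

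Order by extension the weak solutions with initial state $U_0$ that are defined on an interval $[0,T)$ and have non--increasing energy. By Zorn's lemma there is a maximal one. Suppose that it has $T<\infty$. The equations and the energy bound show that $U(t)$ has a weak limit $U(T)$ as $t\nearrow T$, and $E(U(T))\le\inf_{t<T}E(U(t))$. The solution can then be continued from $U(T)$ with constant energy, contrary to maximality. The proof of Theorem \ref{T2} is complete.

\subsection{Points of strong continuity}

\begin{Lemma}\label{strong}
If states $U_n$ converge weakly in $X$ to a state $U$ and $E(U_n)\to E(U)$, then $U_n\to U$ in $L^1$.
\end{Lemma}

\begin{proof}
The kinetic and potential energies are both lower semicontinuous, so each of them converges. By uniform convexity, $\vr_n\to\vr$ in $L^\gamma$. Any weak $L^2$ limit point $v$ of $\vm_n/\sqrt{\vr_n}$ satisfies $\sqrt\vr\,v=\vm$. Hence
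\[
\|v\|_{L^2}^2\ge\iO\frac{|\vm|^2}{\vr}=\lim\iO\frac{|\vm_n|^2}{\vr_n},
\]
and the convergence to $v$ is strong. Multiplying by $\sqrt{\vr_n}$ gives $\vm_n\to\vm$ in $L^1$.
\end{proof}

Thus a weak solution is strongly continuous wherever its energy is continuous. For a solution with a profile after $\tau$, the converse holds in $(\tau,T)$. Indeed, the local $L^4$ bound turns $L^1$ continuity of $\vm$ into $L^2$ continuity, and $\vr$ is continuous and positive.

\medskip
\emph{Proof of Theorem \ref{T3}.} Assume (ii). The discontinuity set of a map into a metric space is always $F_\sigma$. Let $A$ be the set of times $s$ for which \eqref{adm1} holds, and put
\[
\overline E(t)=\inf\{E(U(s))\mid s\in A,\ s\le t\}.
\]
This function is non--increasing, and $E(U)\le\overline E$ with equality on $A$. At each point of $A$ where $\overline E$ is continuous, $E(U)$ is upper semicontinuous, hence continuous. Such points have full measure, and (i) follows.

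For the converse, put $e_+=E_0+\ep$. Let $e_-=E_0+\ep/2$ in case (I), and $e_-=(E_0+H_*)/2$ in case (II). Then $e_-$ is continuous and non--increasing, and $e_-<e_+$ on $(\tau,T]$. By Theorems \ref{T1} and \ref{T2}, each lower semicontinuous $e$ with $e_-\le e\le e_+$ is the profile after $\tau$ of infinitely many weak solutions with energy at most $e_+$. Their times of strong discontinuity in $(\tau,T)$ are exactly the discontinuity points of $e$.

Assume (i), and write $\mathcal S=\bigcup_{j\ge1}F_j$ with compact null sets $F_j$. The function
\[
e=e_+-(e_+-e_-)\sum_{j\ge1}2^{-j}\mathbf 1_{F_j}
\]
is lower semicontinuous. It is continuous at each point outside $\mathcal S$, because the series converges uniformly. It is discontinuous at each point of $\mathcal S$, because $e<e_+$ there while $e=e_+$ almost everywhere. The corresponding solutions satisfy \eqref{adm1}, and $e'=0$ in \eqref{local}.

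If $\mathcal S=\{\tau_j\}$ is countable, we may instead take
\[
e=e_+-\sum_j2^{-j}\big(e_+-e_-(\tau_j)\big)\mathbf 1_{[\tau_j,T]}.
\]
This function is lower semicontinuous and non--increasing, lies between $e_-$ and $e_+$, and jumps exactly on $\mathcal S$. This finishes the proof of Theorem \ref{T3}.

\end{document}
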